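\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\tv}{{\textsc{tv}}}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Cutoff for the supercritical contact process on the lattice}
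\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The supercritical contact process on a large torus spends a very long time in a metastable state before dying out. We determine when it reaches this state. For every $d\geq2$ and every infection rate $\lambda>\lambda_c$, the process on $(\Z/n\Z)^d$ started from all sites infected converges to its quasi-stationary distribution with total-variation cutoff at time $\frac{d}{2\gamma}\log n$ and an $O(1)$-window. Here $\gamma$ is the exponential rate of the tail of finite extinction times on $\Z^d$. (The standard coupling bound is twice this time.)

Furthermore, no initial state without large holes is slower by more than $O(1)$, and i.i.d.\ initial states have cutoff at the same time for all densities with at most one exception.
\end{abstract}

\maketitle

\section{Introduction}

The contact process, introduced by Harris~\cite{Harris}, is the basic lattice model for an epidemic without immunity: each infected site recovers at rate $1$ and infects each of its neighbors at rate $\lambda$. Above the critical value $\lambda_c=\lambda_c(\Z^d)$, the process on $\Z^d$ has two extremal stationary measures, the point mass on the empty set and the \emph{upper invariant measure} $\nu$. In finite volume it always dies out, but only after a long stay in a metastable state. The end of this stay has been studied in depth: on boxes, the extinction time is exponential in the volume and asymptotically memoryless~\cite{CGOV,DS,M93,M99}. This paper concerns its beginning, and addresses the following two questions.

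\smallskip
\noindent(i) \emph{Coupling time vs.\ mixing time.}
Start with all sites infected. When does the law of the whole configuration become close in total variation to the metastable state? Is the transition abrupt, that is, is there \emph{cutoff} in the sense of Aldous and Diaconis~\cite{AD}?

Previous results: the exponential estimates that follow from the work of Bezuidenhout and Grimmett~\cite{BG} give the order $\log n$. The monotone coupling succeeds once the expected excess of infected sites is $o(1)$, whereas counting infected sites detects the initial state only while this excess is above the square root of the volume. These bounds differ by a factor of $2$. Cutoff was proved for the mean-field epidemic with self-infection~\cite{HLR}, which is a birth-and-death chain. On the lattice it was not known, to our knowledge, for any $d$ and any $\lambda>\lambda_c$. (See~\cite{DM} for general bounds on convergence to quasi-stationarity.)

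\smallskip
\noindent(ii) \emph{Uniqueness vs.\ coexistence.}
Can one establish cutoff within one phase of a non-reversible system that has several, all the way to its critical point?

Previous results: Lubetzky and Sly proved cutoff for the Ising model on the lattice~\cite{LS1}, and with information percolation obtained an $O(1)$-window at all temperatures above the critical one~\cite{LS2}. Their method was extended to Swendsen--Wang, random-cluster and Potts dynamics~\cite{NS,GS,YS}. These chains are reversible, and are studied in regimes where all backward histories die out. Recently Pedrotti and Salez~\cite{PS} bounded the window of a general Markov process in terms of a Poincar\'e inequality along the evolution, which they verify under positive curvature; this does not locate the cutoff. For the supercritical contact process, a positive fraction of the histories survive, some flip rates vanish, and the target measure has no explicit form.

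\subsection{Results}
Fix $d\geq2$ and $\lambda>\lambda_c$. Let $\tau^0$ be the extinction time of the process on $\Z^d$ started from the origin, and set
\begin{equation}\label{eq-gamma}
m(t)=\P(t<\tau^0<\infty)\,,\qquad \gamma=-\lim_{t\to\infty}\frac1t\log m(t)\,,\qquad t_n=\frac{d}{2\gamma}\log n\,.
\end{equation}
The limit exists and lies in $(0,\infty)$ (see Lemma~\ref{l:rate}). By duality, $m(t)$ is the excess of the density at time $t$, started from all sites infected, over the density of $\nu$.

Let $V=(\Z/n\Z)^d$ and $N=n^d$, and identify a configuration with its set of infected sites. Let $\mu_t$ be the law at time $t$ of the contact process on $V$ started from $V$. Let $q_n$ be its \emph{quasi-stationary distribution}, the unique law on nonempty sets that is invariant under the dynamics conditioned on survival. Define $\tmix(\epsilon)=\inf\{t:\|\mu_t-q_n\|_\tv\leq\epsilon\}$. Our main result is cutoff throughout the supercritical phase.

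\begin{maintheorem}\label{thm-main}
Let $d\geq2$ and $\lambda>\lambda_c$. There exists $C=C(d,\lambda)$ such that, for any fixed $s\geq0$ and all large enough $n$,
\begin{align}
\|\mu_{t_n+s}-q_n\|_\tv&\leq Ce^{-\gamma s}\,,\label{eq-upper}\\
\inf_{t\leq t_n-s}\|\mu_{t}-q_n\|_\tv&\geq 1-Ce^{-2\gamma s}\,.\label{eq-lower}
\end{align}
In particular, $\tmix(\epsilon)=\frac{d}{2\gamma}\log n+O(1)$ for every fixed $0<\epsilon<1$.
\end{maintheorem}

Extinction by these times has probability $o(1)$, so the same holds if $\mu_t$ is conditioned on survival.

Some restriction on the initial state is needed for logarithmic mixing, since the infection takes time of order $n$ to cross the torus. Say that a product measure $\pi$ on subsets of $V$ is \emph{$r$-dense} if every ball of radius $r$ contains an infected site with probability at least $\frac12$. This covers every deterministic set that meets all balls of radius $r$, and also the i.i.d.\ measure $\pi_\rho$ of density $\rho>0$ for a suitable $r$. Write $\mu_t^\pi$ for the law at time $t$ started from $\pi$.

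\begin{maintheorem}\label{thm-initial}
Let $d\geq2$ and $\lambda>\lambda_c$.
\begin{enumerate}[\it1.]
\item (Dense initial states) For every $r$, the bound~\eqref{eq-upper} holds for $\mu_t^\pi$, uniformly over all $r$-dense $\pi$, with $C=C(d,\lambda,r)$.
\item (I.i.d.\ initial states) For all $\rho\in(0,1]$ with at most one exception, the bound~\eqref{eq-lower} also holds for $\mu_t^{\pi_\rho}$, with $C=C(d,\lambda,\rho)$. Hence there is cutoff at $t_n$ with an $O(1)$-window.
\end{enumerate}
\end{maintheorem}

The proof also applies to the infinite system observed in a box.

\begin{maincorollary}\label{cor-box}
The bounds~\eqref{eq-upper}--\eqref{eq-lower} hold when $\mu_t$ and $q_n$ are replaced by the marginals on $\{1,\ldots,n\}^d$ of the process on $\Z^d$ started from all sites infected and of $\nu$, respectively.
\end{maincorollary}

\begin{remark*}
We do not treat $d=1$. In higher dimensions, an infection that eventually dies out is very unlikely to stay large for a long time (Lemma~\ref{l:fat}), and a hole of radius $\ell$ has probability $e^{-\omega(\ell)}$. The proof uses both facts.
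\end{remark*}

\subsection{Methods: pivotal sites, pruned paths and thin times}
At time $t_n$, about $\sqrt N$ sites are still infected only because of the initial state, and we must show that they cannot be detected. In~\cite{LS2} the analogous sites are hidden, through a second moment lemma of Miller and Peres~\cite{MP}, among independent clusters of histories. Here all surviving histories merge, so we proceed differently.

\subsubsection*{Pivotal sites}
We differentiate the law at time $t$ with respect to the initial state, so that only one initial site is changed at a time. A final site $y$ feels such a change only if its history reaches time $0$ while almost missing the initial infection. This has probability $O(e^{-\gamma t})$.

\subsubsection*{Pruned paths}
The effect of the change is written as a telescoping sum of single-site differences. Each is evaluated at a configuration obtained by deleting the unused arrows that leave one path of the graphical construction. The point is that this operation costs only a factor $e^{2d\lambda}$ per unit of time, however many sites it affects. We show that the laws of these configurations have $L^2$-bounded densities with respect to the law of the process. A martingale identity bounds the sum of the squared single-site differences, and Cauchy--Schwarz then gives $\sqrt N e^{-\gamma t}$ in place of the coupling bound $Ne^{-\gamma t}$.

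\subsubsection*{Thin times}
To bound the densities, we resample the history of $y$ and correct the resulting configuration at a time when only a few sites need correcting. Paying for a modification at a time when the history is thin is the idea behind the cut-sets of~\cite{LS2}. Here a correction within the last $k$ time units costs $e^{Ck}$, while the absence of a thin time has super-exponentially small probability in $k$. The latter is shown by running independent attempts at survival in parallel tubes.

\subsection{Organization}
In \S\ref{sec:late} we recall the required background and study infections that die out late. In \S\ref{sec:influence} we set up the bound on the influence of the initial state and state two key lemmas. In \S\ref{sec:cutoff} we prove Theorem~\ref{thm-main}, Part~1 of Theorem~\ref{thm-initial} and Corollary~\ref{cor-box} modulo these lemmas, whose proofs occupy \S\ref{sec:analysis}. Finally, \S\ref{sec:iid} treats i.i.d.\ initial states.

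\section{Infections that die out late}\label{sec:late}

\subsection{Preliminaries}\label{sec:prelim}
We refer to~\cite{Liggett} for background. Throughout, $B(x,\ell)$ is the closed ball in the graph metric, and
\[ \kappa=1+2d\lambda\,,\qquad v=8\kappa\,.\]
The constants $c,C>0$ may change from line to line. They depend only on $d,\lambda$ and, where present, on the parameters $b,r,\rho$.

\subsubsection*{Graphical construction}
Let $\omega$ be a Poisson process of \emph{marks}: recovery marks at rate $1$ at each site, and arrows at rate $\lambda$ along each directed edge. A \emph{path} moves forward in time and may jump along arrows. It is \emph{open} if it meets no recovery mark. Then $\xi_t^A=\xi_t^A(\omega)$ is the set of sites reached at time $t$ by open paths from $A\times\{0\}$. We write $P_t$ for the semigroup and $(\cF_t)$ for the filtration of the marks.

Given a target time $t$, the \emph{history} of a set $B$ at \emph{depth} $u\in[0,t]$ is
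\[ A_u^B=\{z:\text{ an open path joins $(z,t-u)$ to $B\times\{t\}$}\}\,.\]
The process $(A_u^B)_{u\leq t}$ is a contact process started from $B$, and $\xi_t^A\cap B\neq\emptyset$ iff $A_t^B\cap A\neq\emptyset$.

A \emph{chain} is a sequence of arrows that can be traversed consecutively by a path. In a time interval of length $u$, the expected number of chains of $i$ arrows that begin (or end) at a given site is
\begin{equation}\label{eq-speed}
(2d\lambda u)^i/i!\,,\qquad\text{which is at most $e^{-i}$ when $i\geq vu$.}
\end{equation}

\subsubsection*{The supercritical phase}
On $\Z^d$, let $\tau^A$ be the extinction time from a finite set $A$, and set
\[ h(A)=\P(\tau^A<\infty)\,,\qquad\theta=\P(\tau^0=\infty)\,,\qquad p(t)=\P(|\xi_t^0|=1)\,.\]
We use three known facts, valid for every $\lambda>\lambda_c$.
\begin{enumerate}[(F1)]
\item (Exponential estimates, \cite[Theorem~I.2.30]{Liggett}.) $m(t)\leq Ce^{-ct}$ and $h(A)\leq e^{-c|A|}$.
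\item (Survival in tubes, \cite{BG}; see \cite[Lemma~3.2]{vdBB}.) There is an $L$ such that the process restricted to $\Z\times\{0,\ldots,L-1\}^{d-1}$, started from any one site, has an extinction time $\hat\tau$ with $\P(\hat\tau=\infty)\geq c$ and $\P(u<\hat\tau<\infty)\leq Ce^{-cu}$.
\item (Shape theorem, \cite{BG,DG}.) There is a $c_1\in(0,1]$ such that, conditionally on $\tau^0=\infty$, the probability that $\xi_s^0$ and $\xi_s^{\Z^d}$ agree on $B(0,c_1s)$ tends to $1$ as $s\to\infty$.
\end{enumerate}
We also record three elementary relations:
\begin{equation}\label{eq-basic}
h(A)\geq\kappa^{-|A|}\,,\qquad m(t)=\int_t^\infty p(s)\,ds\,,\qquad m(t+u)\geq e^{-\kappa u}m(t)\,.
\end{equation}
The first holds since each site recovers before sending an arrow with probability $1/\kappa$. The second holds since extinction occurs only from singletons, at rate $1$. The third follows from $p(t+u)\geq e^{-\kappa u}p(t)$, as a singleton may stay unchanged.

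\subsubsection*{From the torus to $\Z^d$}
Fix $y\in V$ and identify the marks on $V$ and on $\Z^d$ within $B(y,n/3)$. By~\eqref{eq-speed}, for large $n$ and outside an event of probability $e^{-2n}$, neither graph has a chain of at least $n/20$ arrows in $[0,\sqrt n]$ that begins or ends in this ball. In that case, up to depth $\sqrt n$, the sites of $B(y,n/10)$ have the same histories on both graphs, and no other history meets that of $y$. Thus events defined by these histories have the same probability on both graphs up to an error $e^{-n}$. Likewise, a nonnegative function of them that is at most $N$ on the torus has a torus expectation at most $e^{-n}$ above its expectation on $\Z^d$. We refer to this as \emph{localization}.

\subsection{The cost of staying large}
For the rest of this section we work on $\Z^d$. For an integer $K\geq1$, let $F_K(s)$ be the Lebesgue measure of $\{u\leq s:|\xi_u^A|>K\}$, and let $F_K=F_K(\infty)$. The next proof is a restart argument in the style of~\cite{Durrett}, carried out in many tubes at once.

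\begin{lemma}\label{l:fat}
There is a $c_0>0$ such that, with $a_K=c_0\sqrt K$, every finite $A$ and every $K\geq1$ satisfy
\[ \E\big[e^{a_KF_K}\,;\,\tau^A<\infty\big]\leq1\,.\]
\end{lemma}

\begin{proof}
By (F2) and dominated convergence, there is an $\epsilon>0$ with $\E[e^{\epsilon\hat\tau};\hat\tau<\infty]\leq1$ for every starting site in the tube. For $i=1,2$, tile $\Z^d$ by copies of this tube parallel to the $i$-th axis. Let $N_i(s)$ be the number of these tubes that meet $\xi_s^A$, and let $O_i=\int_0^\infty N_i(s)\,ds$. We claim that
\begin{equation}\label{eq-occupation}
\E\big[e^{\epsilon O_i}\,;\,\tau^A<\infty\big]\leq1\,.
\end{equation}
Whenever a tube contains an infected site and has no \emph{attempt} running, start one: pick an infected site of the tube by a fixed rule, and run from it the process restricted to the tube. An attempt is always contained in $\xi^A$, so $O_i$ is the total duration of all the attempts.

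Order the attempts by their starting times $\sigma_j$, breaking ties by a fixed rule, and let $D_j$ be their durations. On $\{\sigma_j<\infty\}$, the variables $D_1,\ldots,D_{j-1}$ are determined by $\cF_{\sigma_j}$ and by the later marks inside tubes other than that of attempt $j$. Given all of these, $D_j$ is distributed as $\hat\tau$ for some starting site, by the strong Markov property. Therefore $\prod_{j\leq J}e^{\epsilon D_j}\one_{\{D_j<\infty\}}$ has expectation at most $1$ for every $J$, where an attempt that never starts contributes a factor $1$. On $\{\tau^A<\infty\}$ there are finitely many attempts, all of finite duration, so Fatou's lemma gives~\eqref{eq-occupation}.

Two tubes from different tilings share at most $L^d$ sites. Hence $|\xi_s^A|>K$ implies $N_1(s)N_2(s)\geq KL^{-d}$, and so $\frac12(O_1+O_2)\geq L^{-d/2}\sqrt K\,F_K$. The lemma follows from~\eqref{eq-occupation} and Cauchy--Schwarz, with $c_0=\epsilon L^{-d/2}$.
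\end{proof}

For $b>0$ define the weight
\[ \Psi_b(A)=e^{-b|A|}\one_{\{A\neq\emptyset\}}\,.\]
The following lemma shows that being alive but small at time $t$ has probability $O(m(t))$. Losing no more than a constant factor here is what yields the bounded window.

\begin{lemma}\label{l:small}
For every $b>0$ there are $K_0,c,C>0$ such that, for all finite $A$, $K\geq K_0$, $0\leq k\leq t$ and $u\geq0$,
\begin{equation}\label{eq-small-fat}
\E\big[\Psi_b(\xi_t^A)\,;\,F_K(k)\geq u\big]\leq C^K\exp\big(\kappa k-c\sqrt K\,u-c|A|\big)\,m(t)\,.
\end{equation}
In particular,
\begin{equation}\label{eq-small}
\E\,\Psi_b(\xi_t^A)\leq C\,\Psi_c(A)\,m(t)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta=\min\{1,b/\log\kappa\}$, so that $e^{-b|A|}\leq h(A)^\beta$ by~\eqref{eq-basic}. Choose $K_0$ with $\beta a_{K_0}\geq2\kappa$. We first show that
\begin{equation}\label{eq-small-one}
\E\,\Psi_b(\xi_t^0)\leq Cm(t)\,.
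\end{equation}
Take $K=K_0$. For an integer $0\leq j\leq t$, let $\sigma_j$ be the first time $s\geq(t-j-1)^+$ with $|\xi_s^0|\leq K$, and set
\[ E_j=\big\{\sigma_j\leq t-j\,,\ \xi^0_{\sigma_j}\neq\emptyset\,,\ |\xi_s^0|>K\text{ for all }s\in(t-j,t]\big\}\,.\]
These events cover $\{\xi_t^0\neq\emptyset\}$, as one sees by taking the largest $j$ for which the last condition holds. By Jensen's inequality and Lemma~\ref{l:fat}, on $\{\sigma_j\leq t-j\}$,
\[ \E\big[h(\xi_t^0)^\beta\one_{E_j}\mid\cF_{\sigma_j}\big]\leq\P\big(E_j\,,\,\tau^0<\infty\mid\cF_{\sigma_j}\big)^\beta\leq e^{-2\kappa j}\,.\]
By~\eqref{eq-basic},
\[ \P\big(\sigma_j<\infty\,,\,\xi^0_{\sigma_j}\neq\emptyset\big)\leq\kappa^Km\big((t-j-1)^+\big)\leq\kappa^Ke^{\kappa(j+1)}m(t)\,.\]
Multiplying the two bounds and summing over $j$ gives~\eqref{eq-small-one}.

Now let $K\geq K_0$, and let $\sigma$ be the minimum of $t$ and the first time $s\geq k$ with $|\xi_s^A|\leq K$. Then
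\begin{equation}\label{eq-at-sigma}
\E\big[\Psi_b(\xi_t^A)\mid\cF_\sigma\big]\leq C^Ke^{\kappa\sigma}\,m(t)\,h(\xi_\sigma^A)^\beta\,.
\end{equation}
Indeed, if $\sigma<t$ then, since $\Psi_b(A_1\cup A_2)\leq\Psi_b(A_1)+\Psi_b(A_2)$, the left side is at most $CKm(t-\sigma)$ by~\eqref{eq-small-one}, and we apply~\eqref{eq-basic}. If $\sigma=t$, we use $\Psi_b\leq h^\beta$ and $e^{\kappa t}m(t)\geq m(0)>0$.

On the $\cF_\sigma$-measurable event $\{F_K(k)\geq u\}$ we have $0\leq\sigma-k\leq F_K(\sigma)-u$, and so
\[ e^{\kappa\sigma}\leq e^{\kappa k}e^{\beta a_K(F_K(\sigma)-u)/2}\,.\]
Finally, by Jensen's inequality, Cauchy--Schwarz and Lemma~\ref{l:fat},
\[ \E\Big[\big(e^{a_KF_K(\sigma)/2}h(\xi_\sigma^A)\big)^\beta\Big]\leq\E\big[e^{a_KF_K/2};\tau^A<\infty\big]^\beta\leq h(A)^{\beta/2}\,.\]
Together with~\eqref{eq-at-sigma} and (F1), this proves~\eqref{eq-small-fat}. The case $K=K_0$, $k=u=0$ is~\eqref{eq-small}.
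\end{proof}

\subsection{The decay rate}

\begin{lemma}\label{l:rate}
The limit $\gamma$ in~\eqref{eq-gamma} exists and satisfies $0<\gamma\leq\kappa$. Both $m(t)$ and $p(t)$ lie between $ce^{-\gamma t}$ and $Ce^{-\gamma t}$ for all $t\geq0$.
\end{lemma}

\begin{proof}
By (F1), $h(A)\one_{\{A\neq\emptyset\}}\leq\Psi_b(A)$ for some $b>0$. The Markov property and two applications of~\eqref{eq-small} then give
\[ m(t+s)\leq\E\,\Psi_b(\xi^0_{t+s})\leq Cm(s)\,\E\,\Psi_c(\xi_t^0)\leq Cm(s)m(t)\,.\]
By Fekete's lemma, $\gamma$ exists and $m(t)\geq ce^{-\gamma t}$. The bounds $0<\gamma\leq\kappa$ follow from (F1) and~\eqref{eq-basic}. Next, $p(t)^j\leq p(jt)\leq\kappa\, m(jt)$ for every integer $j\geq1$. Hence $p(t)\leq e^{-\gamma t}$, and so $m(t)\leq e^{-\gamma t}/\gamma$. Finally, for a large constant $T$ and $t\geq T$,
\[ e^{-\gamma t}\leq m(t-T)-m(t)=\int_{t-T}^tp(s)\,ds\leq Te^{\kappa T}p(t)\,,\]
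while $p(t)\geq e^{-\kappa T}$ for $t\leq T$.
\end{proof}

\section{The influence of the initial state}\label{sec:influence}

We return to the torus. Let $\pi$ be $r$-dense, and let $\eta\sim\pi$ be independent of $\omega$. For a function $f$ on configurations, define
\[ \Delta_t(f)=\sum_{x\in V}\Big|\E\big[f(\xi_t^{\eta\cup\{x\}})-f(\xi_t^{\eta\setminus\{x\}})\big]\Big|\,.\]
All of our upper bounds will follow from the next estimate.

\begin{proposition}\label{p:influence}
For all large $n$, all $r$-dense $\pi$, all $3\leq t\leq\sqrt n$ and all $f$ with values in $[0,1]$,
\[ \Delta_t(f)\leq C\big(\sqrt Ne^{-\gamma t}+Ne^{-2\gamma t}\big)\,.\]
\end{proposition}

In the rest of this section, and in \S\ref{sec:analysis}, the target time $t\in[2,\sqrt n]$ is fixed.

\subsection{Pivotal sites and pruned paths}
The set of sites \emph{pivotal} for $y$ is
\[ \cP_y=\big\{x:y\in\xi_t^{\eta\cup\{x\}}\setminus\xi_t^{\eta\setminus\{x\}}\big\}=\big\{x\in A_t^y:A_t^y\cap\eta\subset\{x\}\big\}\,.\]
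For a path $\Gamma$, let $\omega^\Gamma$ be obtained from $\omega$ by deleting every arrow that starts at a space-time point of $\Gamma$ and is not traversed by $\Gamma$. Write $\nabla_yg(\zeta)=g(\zeta)-g(\zeta\setminus\{y\})$.

\begin{lemma}\label{l:telescope}
Almost surely, for every $y$ and $x\in\cP_y$ one can choose an open path $\Gamma_{x,y}$ from $(x,0)$ to $(y,t)$ so that the configurations $H_{x,y}=\xi_t^{\eta\cup\{x\}}(\omega^{\Gamma_{x,y}})$ satisfy, for every $x$ and every function $g$,
\[ g(\xi_t^{\eta\cup\{x\}})-g(\xi_t^{\eta\setminus\{x\}})=\sum_{y\,:\,x\in\cP_y}\nabla_yg(H_{x,y})\,.\]
\end{lemma}

\begin{proof}
Fix $x$. We show by induction over the marks that at each time $s$ there is a sequence
\[ \xi_s^{\eta\setminus\{x\}}=H_0\subset H_1\subset\cdots\subset H_j=\xi_s^{\eta\cup\{x\}}\,,\qquad H_i\setminus H_{i-1}=\{y_i\}\,,\]
in which $H_i=\xi_s^{\eta\cup\{x\}}(\omega^{\Gamma_i})$ for an open path $\Gamma_i$ from $(x,0)$ to $(y_i,s)$, for each $i\geq1$. The lemma is the case $s=t$.

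At time $0$ take $j=1$ and $y_1=x$. Let $T$ be the action of the next mark on configurations, so that $T(H_i)=T(H_{i-1})\cup T(\{y_i\})$. Consider the step from $T(H_{i-1})$ to $T(H_i)$.

If the mark is not an arrow out of $y_i$, then $T(\{y_i\})\subset\{y_i\}$. Either the step is trivial and we discard it, or it adds $y_i$ and we let $\Gamma_i$ stay at $y_i$.

If the mark is an arrow from $y_i$ to $w$, then $T(H_{i-1})=H_{i-1}$ and $T(H_i)=H_i\cup\{w\}$. We keep the step $H_{i-1}\subset H_i$ with the path that stays at $y_i$, for which this arrow is deleted. If $w\notin H_i$, we add the step $H_i\subset H_i\cup\{w\}$ with the path that follows the arrow.
\end{proof}

\subsection{Resampling and good scales}
Fix $y$, and let $(\tilde\eta,\tilde\omega)$ be an independent copy of $(\eta,\omega)$. Exploring the history of $y$ backward in time reads, at depth $u$, the recovery marks on $A_u^y$ and the arrows pointing into $A_u^y$. At the end it reads $\eta$ on $A_t^y$. Let $(\eta',\omega')$ be equal to $(\tilde\eta,\tilde\omega)$ on the region that is read, and to $(\eta,\omega)$ elsewhere. Put $\xi'_s=\xi_s^{\eta'}(\omega')$.

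\begin{lemma}\label{l:resample}
Fix $u\in[0,t]$ and condition on the marks of $\omega$ in $(t-u,t]$. Then $(\eta',\omega'|_{[0,t-u]})$ has the law of $(\eta,\omega|_{[0,t-u]})$ and is independent of $\cP_y$.
\end{lemma}

\begin{proof}
Under the conditioning, $A_u^y$ is fixed. Below depth $u$, the region that is read is predictable for the backward filtration of $(\omega,\tilde\omega)$. Exchanging $\omega$ and $\tilde\omega$ on a predictable region leaves their deterministic compensators unchanged, so it produces two independent Poisson processes. Exchange also $\eta$ and $\tilde\eta$ on $A_t^y$, a set that is independent of both. We obtain two independent pairs with the original law. One is $(\eta',\omega')$. The other agrees with $(\eta,\omega)$ on all that was read, and so it determines $\cP_y$.
\end{proof}

The sites whose state may depend on the history of $y$ form the set
\[ Z=\big\{z:\ A_u^z\cap A_u^y\neq\emptyset\text{ for some }u\leq t\,,\ \text{ and }\ A_t^z\cap\eta\subset A_t^y\big\}\,,\]
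which contains $y$. Let $W$ be a large integer, to be chosen in Lemma~\ref{l:tail}. For an integer $1\leq k\leq t-1$ set
\begin{equation}\label{eq-scales}
K=\lceil k^{1/4}\rceil\,,\qquad\ell=\lceil k^{2/3}\rceil\,,\qquad\delta=k^{-d-3}\,,\qquad R=Wk\,,\qquad Q=B(y,2R)\,,
\end{equation}
and let $U_k=\{0,\delta,2\delta,\ldots,k-\delta\}$.

\begin{definition}[Good scale]
Let $G_k$ be the event that some $u\in U_k$ satisfies all of the following.
\begin{enumerate}[(G1)]
\item Thin history: $A_u^Z\subset B(y,R)$ and $|A_u^Z|\leq K$.
\item Quiet interval: no mark of $\omega'$ in $[t-u-\delta,t-u]$ involves a site of $Q$.
\item No holes: every site of $B(y,R)$ is within distance $\ell$ of $\xi'_{t-u}$.
\end{enumerate}
Also set $G_0=\emptyset$.
\end{definition}

The two key lemmas are as follows. Both hold for all large $n$, and both are proved in \S\ref{sec:analysis}.

\begin{lemma}\label{l:density}
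For every $W$ there is a $C_W$ such that, for all $1\leq k\leq t-1$ and all $f\geq0$,
\[ \E\Big[\sum_{x\in\cP_y}f(H_{x,y})\,;\,G_k\Big]\leq C_W\,e^{2\kappa k}\,e^{-\gamma t}\,\mu_t^\pi(f)\,.\]
\end{lemma}

\begin{lemma}\label{l:tail}
There are $W$ and $C$ such that, for all $0\leq k\leq t-1$,
\[ \E\big[|\cP_y|\,;\,G_k^c\big]\leq C\,e^{-3\kappa k}\,e^{-\gamma t}\,.\]
\end{lemma}

\section{Cutoff with a bounded window}\label{sec:cutoff}

\subsection{The quasi-stationary distribution}
Let $\alpha_n$ be the extinction rate under $q_n$, so that $q_nP_u=e^{-\alpha_nu}q_n+(1-e^{-\alpha_nu})\delta_\emptyset$. The following lemma lets us replace $q_n$ by $\mu_{\sqrt n}$. It is a coupling argument of the kind used for metastability in~\cite{M93}.

\begin{lemma}\label{l:qsd}
For all large $n$ we have $\alpha_n\leq e^{-c\sqrt n}$ and $\|\mu_{\sqrt n}-q_n\|_\tv\leq e^{-c\sqrt n}$.
\end{lemma}

\begin{proof}
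Let $s=\sqrt n-1$ and $u\in[0,1]$. The sets $\{y:A_s^y\neq\emptyset\}$ and $\{y:A_{s+u}^y\neq\emptyset\}$ have laws $\mu_s$ and $\mu_{s+u}$, so localization gives $\|\mu_{s+u}-\mu_s\|_\tv\leq N(m(s)+e^{-n})$. Since the semigroup contracts total variation, summing over unit intervals yields
\begin{equation}\label{eq-plateau}
\|\mu_T-\mu_{\sqrt n}\|_\tv\leq e^{-c\sqrt n}\qquad\text{for }\sqrt n\leq T\leq T_*:=e^{\gamma\sqrt n/2}\,.
\end{equation}
In particular, each site is infected under $\mu_{T_*}$ with probability at least $\theta/2$. By duality, the process from any nonempty set survives until $T_*$ with probability at least $\theta/2$. Thus $e^{-\alpha_nT_*}\geq\theta/2$, which bounds $\alpha_n$.

We next show that there is a constant $C_1$ such that, for every nonempty $A\subset V$,
\begin{equation}\label{eq-couple}
\P\big(\xi_{C_1n}^A=\xi_{C_1n}^V\big)\geq\theta/2\,.
\end{equation}
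Let $T=n/(20v)$ and $w=\lfloor c_1T/4\rfloor$. Call $z$ a \emph{seed at stage $j$} if the processes started at time $jT$ from $\{z\}$ and from $V$ agree on $B(z,4w)$ at time $(j+1)T$. By~\eqref{eq-speed}, with probability $1-o(1)$ no path moves a distance $n/20$ during a stage, so (F1) and (F3) apply. A given site is therefore a seed with probability at least $\theta-o(1)$. For fixed $J$, any $J$ sites in a ball of radius $w$ include a seed with probability at least $1-e^{-cJ}-o(1)$.

Under $\mu_{\sqrt n}$, a ball $B$ of radius at most $w$ is healthy with probability at most $h(B)+e^{-n}$. By~\eqref{eq-plateau}, for fixed $j\geq1$ and $J$, a given ball of radius $w/2$ thus contains $J$ sites of $\xi_{jT}^V$ with probability $1-o(1)$. Cover $V$ by $O(1)$ such balls and put $j_0=\lceil dn/w\rceil=O(1)$. Since $J$ is arbitrary, with probability $1-o(1)$ the following holds for all $1\leq j\leq j_0$: every site is within distance $w$ of a seed at stage $j$ that belongs to $\xi_{jT}^V$.

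Assume this event, and suppose that a given $x\in A$ is a seed at stage $0$. Then $\xi_T^A$ and $\xi_T^V$ agree on $B(x,4w)$. If the two processes agree on $B(x,l)$ at time $jT$, where $l\geq w$, then every site of $B(x,l+w)$ is within distance $3w$ of a seed in $B(x,l)\cap\xi_{jT}^A$. So they agree on $B(x,l+w)$ at time $(j+1)T$. After stage $j_0$ they agree everywhere, which proves~\eqref{eq-couple}.

Applying~\eqref{eq-couple} in consecutive intervals gives $\P(\emptyset\neq\xi^A_{n^2}\neq\xi^V_{n^2})\leq e^{-cn}$. Averaging over $A\sim q_n$, we get $\|q_n-\mu_{n^2}\|_\tv\leq2\alpha_nn^2+e^{-cn}$, and~\eqref{eq-plateau} completes the proof.
\end{proof}

\subsection{Upper bound modulo Lemmas~\ref{l:density}--\ref{l:tail}}

\begin{proof}[Proof of Proposition~\ref{p:influence}]
Let $2\leq t\leq\sqrt n$, and let $g$ take values in $[0,1]$. By Lemma~\ref{l:telescope},
\[ \Delta_t(g)\leq\sum_y\E\sum_{x\in\cP_y}|\nabla_yg(H_{x,y})|\,.\]
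Fix $y$ and let $k_*=\lfloor t\rfloor-1$. The events $G_k\setminus G_{k-1}$ for $1\leq k\leq k_*$, together with $G_{k_*}^c$, cover the probability space. By Cauchy--Schwarz, Lemma~\ref{l:tail}, and Lemma~\ref{l:density} with $f=(\nabla_yg)^2$,
\[ \E\Big[\sum_{x\in\cP_y}|\nabla_yg(H_{x,y})|\,;\,G_k\setminus G_{k-1}\Big]\leq Ce^{-\kappa k/2}\,e^{-\gamma t}\,\mu_t^\pi\big((\nabla_yg)^2\big)^{1/2}\,.\]
The event $G_{k_*}^c$ contributes at most $Ce^{-2\gamma t}$, by Lemma~\ref{l:tail} and $\gamma\leq\kappa$. Summing over $k$ and then over $y$ gives
\begin{equation}\label{eq-energy}
\Delta_t(g)\leq Ce^{-\gamma t}\sqrt{N\,\cE_t(g)}+CNe^{-2\gamma t}\,,\qquad\text{where }\ \cE_t(g)=\sum_y\mu_t^\pi\big((\nabla_yg)^2\big)\,.
\end{equation}

Now let $t\geq3$. We use the standard semigroup formula for the variance (see, e.g., \cite{BGL}). The martingale $M_u=P_{t-u}f(\xi_u^\eta)$ takes values in $[0,1]$. Its predictable quadratic variation grows at rate at least $\sum_y(\nabla_yP_{t-u}f(\xi_u^\eta))^2$, which is the contribution of the recoveries. Hence
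\[ \int_0^1\cE_{t-s}(P_sf)\,ds\leq\E\big[(M_t-M_{t-1})^2\big]\leq1\,,\]
and so $\cE_{t-s}(P_sf)\leq1$ for some $s\in[0,1]$. As $\Delta_t(f)=\Delta_{t-s}(P_sf)$, the proposition follows from~\eqref{eq-energy} at time $t-s$.
\end{proof}

We can now prove the upper bounds. From the state $V$ the only possible transitions are recoveries, so
\[ \frac{d}{dt}\mu_t(f)=-\sum_x\big[P_tf(V)-P_tf(V\setminus\{x\})\big]\,.\]
In absolute value this is at most $\Delta_t(f)$ for $\pi=\delta_V$. Integrating Proposition~\ref{p:influence} over $[t,\sqrt n]$, and recalling that total variation is at most $1$, we obtain
\begin{equation}\label{eq-upper-final}
\|\mu_t-\mu_{\sqrt n}\|_\tv\leq C\sqrt Ne^{-\gamma t}\qquad(3\leq t\leq\sqrt n)\,.
\end{equation}
Since $\sqrt Ne^{-\gamma(t_n+s)}=e^{-\gamma s}$, this and Lemma~\ref{l:qsd} prove~\eqref{eq-upper}.

For Part~1 of Theorem~\ref{thm-initial}, let $\pi^{(a)}$ be obtained from $\pi$ by adding each site independently with probability $a\in[0,1]$. These product measures are $r$-dense and interpolate between $\pi$ and $\delta_V$. An expectation under a product measure is affine in each site probability, so $|\frac{d}{da}\mu_t^{\pi^{(a)}}(f)|$ is at most $\Delta_t(f)$ for $\pi^{(a)}$. Integrating over $a$ gives $\|\mu_t^\pi-\mu_t\|_\tv\leq C\sqrt Ne^{-\gamma t}$, as required.\qed

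\subsection{Lower bound}\label{sec:lower}
We distinguish the two laws by the number of infected sites. The argument is given for the initial law $\pi_\rho$ with $0<\rho\leq1$; the case $\rho=1$ is the all-infected state. On $\Z^d$, let
\begin{equation}\label{eq-excess}
D_\rho(t)=\E\big[(1-\rho)^{|\xi_t^0|}\,;\,\xi_t^0\neq\emptyset\big]\,,\qquad m_\rho(t)=m(t)-D_\rho(t)\,.
\end{equation}
By duality, the density at time $t$ is $\theta+m_\rho(t)$. By~\eqref{eq-small}, $D_\rho(t)\leq Ce^{-\gamma t}$.

\begin{lemma}\label{l:variance}
Under $\mu_t^{\pi_\rho}$ with $t\leq\sqrt n$, the number of infected sites has variance at most $CN$.
\end{lemma}

\begin{proof}
Let $y,z$ be at distance $l\geq1$, and let $j=l/(3v)$. If $j\geq t$, then by~\eqref{eq-speed} the state of $y$ at time $t$ agrees, outside an event of probability $e^{-l/3}$, with a function of the marks and initial states in $B(y,l/3)$. If $j<t$, the same is true of $\one_{\{A_j^y\neq\emptyset\}}$. This indicator differs from the state of $y$ with probability at most $m(j)+D_\rho(t)+2e^{-n}\leq Ce^{-\gamma j}$. The same applies to $z$, and the two balls are disjoint. So the covariance of the two states is at most $Ce^{-cl}$, and we sum over $y$ and $z$.
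\end{proof}

Suppose that
\begin{equation}\label{eq-amplitude}
|m_\rho(j)|\geq ce^{-\gamma j}\qquad\text{for all large integers }j\,.
\end{equation}
Take $j=\lceil t_n-s\rceil$. By localization, the expected numbers of infected sites under $\mu_j^{\pi_\rho}$ and $\mu_{\sqrt n}$ differ by $N|m_\rho(j)|+o(1)\geq c\sqrt Ne^{\gamma s}$. Lemma~\ref{l:variance} and Chebyshev's inequality give
\[ \|\mu_j^{\pi_\rho}-\mu_{\sqrt n}\|_\tv\geq1-Ce^{-2\gamma s}\,.\]
For $t\leq j$, contraction gives $\|\mu_j^{\pi_\rho}-q_n\|_\tv\leq\|\mu_t^{\pi_\rho}-q_n\|_\tv+\alpha_nj$. By Lemma~\ref{l:qsd}, we conclude that~\eqref{eq-amplitude} implies~\eqref{eq-lower} for $\mu_t^{\pi_\rho}$.

When $\rho=1$ we have $m_\rho=m$, and~\eqref{eq-amplitude} holds by Lemma~\ref{l:rate}. This completes the proof of Theorem~\ref{thm-main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor-box}]
Embed the box in the torus of side $3n$. By~\eqref{eq-speed}, for $t\leq\sqrt{3n}$ the marginals on the box of the processes on this torus and on $\Z^d$ are within $o(1)$ of each other. At time $\sqrt{3n}$ the latter is within $Nm(\sqrt{3n})=o(1)$ of the marginal of $\nu$. So the upper bound follows by projecting~\eqref{eq-upper-final}. For the lower bound, count the infected sites in the box. The means at time $t$ and under $\nu$ differ by $Nm(t)$. The covariance bound in the proof of Lemma~\ref{l:variance} holds on $\Z^d$ at all times, and hence also for $\nu$, so Chebyshev's inequality applies as above.
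\end{proof}

\section{Analysis of the good scales}\label{sec:analysis}

\subsection{Histories that almost miss the initial state}
In this subsection we work on $\Z^d$, with $\eta$ drawn from the product measure whose site probabilities are the periodic extension of those of $\pi$. Let
\[ \phi(A)=|A|\,\one_{\{|A\cap\eta|\leq1\}}\,.\]
If $y\in Z'\subset Z$ then $A_t^{Z'}\cap\eta=A_t^y\cap\eta$, and therefore
\begin{equation}\label{eq-piv-phi}
|\cP_y|\leq\phi(A_t^{Z'})\,.
\end{equation}

A finite set $A$ contains at least $c|A|$ sites whose balls of radius $r$ are disjoint. In each such ball, independently and with probability at least $c$, an open path inside the ball joins its center at time $0$ to a site of $\eta$ at time $1$. Hence
\begin{equation}\label{eq-miss}
\P\big(|\xi_1^A\cap\eta|\leq1\big)\leq Ce^{-c|A|}\,.
\end{equation}
Since $\E|\xi_1^A|^2\leq C|A|^2$, Cauchy--Schwarz gives, for some $b>0$,
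\begin{equation}\label{eq-phi-psi}
\E\,\phi(\xi_1^A)\leq C\,\Psi_b(A)\,.
\end{equation}
Combining this with~\eqref{eq-small} and Lemma~\ref{l:rate}, for every finite $B$ and $0\leq j\leq t-1$ we get
\begin{equation}\label{eq-below}
\E\big[\phi(A_t^B)\ \big|\ \omega|_{(t-j,t]}\big]\leq C\,\Psi_c(A_j^B)\,e^{-\gamma(t-j)}\,.
\end{equation}

We also need a bound on holes. By duality, \eqref{eq-miss}, \eqref{eq-basic} and Jensen's inequality, there is a $\beta\in(0,1]$ such that for all $s\geq1$,
\begin{equation}\label{eq-hole}
\P(\xi_s^\eta\cap B=\emptyset)\leq C\,\E\big[h(\xi_{s-1}^B)^\beta\big]\leq Ch(B)^\beta\leq Ce^{-c|B|}\,.
\end{equation}

\subsection{Change of measure: Proof of Lemma~\ref{l:density}}
Fix $u\in U_k$ and put $s=t-u$. Let $\omega_+$ denote the marks of $\omega$ in $(s,t]$. Write $\Phi(\zeta,\omega_+)$ for the configuration at time $t$ obtained from the configuration $\zeta$ at time $s$ using these marks. The proof rests on three claims. The first shows that it suffices to correct $\xi'_s$ on $A_u^Z$.

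\begin{claim}\label{c:replace}
Let $x\in\cP_y$ and $S=A_u^Z$. There are $S_1\subset S$ and a path $\Gamma$ on $[s,t]$ starting in $S$ such that
\[ H_{x,y}=\Phi\big((\xi'_s\setminus S)\cup S_1\,,\,\omega_+^\Gamma\big)\,.\]
\end{claim}

\begin{proof}
Let $\Gamma$ be the part of $\Gamma_{x,y}$ in $[s,t]$. The path $\Gamma_{x,y}$ lies in the history of $y$, so $\Gamma$ starts in $A_u^y\subset S$. Let $H=\xi_s^{\eta\cup\{x\}}(\omega^{\Gamma_{x,y}})$, so that $H_{x,y}=\Phi(H,\omega_+^\Gamma)$. Put $S_1=H\cap S$ and $H^*=(\xi'_s\setminus S)\cup S_1$. Then $H^*$ agrees with $H$ on $S$, and $H\cap\xi'_s\subset H^*\subset H\cup\xi'_s$. We check that $\Phi(H,\omega_+^\Gamma)$ and $\Phi(H^*,\omega_+^\Gamma)$ agree at each site $z$. In both, the state of $z$ depends only on the input on $A_u^z$.

If $z\in Z$, then $A_u^z\subset S$, where the two inputs agree.

If $A_t^z\cap\eta\not\subset A_t^y$, take an open path from $(x',0)$ to $(z,t)$ with $x'\in\eta\setminus A_t^y$. It avoids the history of $y$, as otherwise $x'\in A_t^y$. So it is open in both $\omega^{\Gamma_{x,y}}$ and $\omega'$, and $x'\in\eta'$. Its position at time $s$ lies in $H\cap\xi'_s$, and $z$ is infected in both configurations.

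In the remaining case, the histories of $z$ and $y$ are disjoint and $A_t^z\cap(\eta\cup\{x\})=\emptyset$. The resampling changes neither the history of $z$ nor the initial state on $A_t^z$. So $A_u^z$ is disjoint from $H\cup\xi'_s$, and $z$ is healthy in both configurations.
\end{proof}

The second claim gives the cost of pruning.

\begin{claim}\label{c:prune}
For every site $z$ and every functional $F\geq0$,
\[ \E\sum_\Gamma F(\omega_+^\Gamma)=e^{2d\lambda u}\,\E F(\omega_+)\,,\]
where the sum is over all paths of $\omega_+$, open or not, from $(z,s)$ to time $t$.
\end{claim}

\begin{proof}
Identify a path with its finite set of arrows, and let $d\Gamma$ be the intensity measure of such sets. By the multivariate Mecke formula~\cite[Theorem~4.4]{LP}, the left side equals $\int\E F\big((\omega_+\cup\Gamma)^\Gamma\big)\,d\Gamma$. For a deterministic $\Gamma$, the arrows starting on $\Gamma$ have total intensity $2d\lambda u$, and deleting them has the same effect on the law of $\omega_+$ as conditioning on their absence. So the integral equals
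\[ e^{2d\lambda u}\int\E\big[F(\omega_+\cup\Gamma)\,;\,\text{no arrow of $\omega_+$ starts on $\Gamma$}\big]\,d\Gamma\,.\]
By the Mecke formula again, the last integral is the expectation of $F(\omega_+)$ times the number of paths from $(z,s)$ that traverse every arrow starting on them. There is exactly one such path.
\end{proof}

The third claim gives the cost of the correction. Let $J=2K\ell$ and $\lambda_1=\min\{\lambda,1\}$.

\begin{claim}\label{c:surgery}
Let $S_1\subset S\subset B(y,R)$ be deterministic sets with $|S|\leq K$. Then for all $g\geq0$,
\[ \E\big[g\big((\xi'_s\setminus S)\cup S_1\big)\,;\,\textup{(G2), (G3)}\big]\leq2^K\Big(\frac{J}{\lambda_1\delta}\Big)^J\mu_s^\pi(g)\,.\]
\end{claim}

\begin{proof}
By Lemma~\ref{l:resample}, $\xi'$ is a contact process started from $\pi$. Let $\zeta$ be a configuration satisfying (G3), and let $\zeta^*=(\zeta\setminus S)\cup S_1$. We can pass from $\zeta$ to $\zeta^*$ by a sequence of $j\leq J$ marks inside $Q$. Namely, infect each missing site of $S_1$ along a shortest route from the infected set and heal the intermediate sites; then heal the sites of $S\setminus S_1$.

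The event $\{\xi'_s=\zeta\}\cap\text{(G2)}$ requires that, during $[s-\delta,s]$, no arrow crosses the boundary of $Q$ and no mark occurs inside $Q$. Replace the second requirement by asking that the marks inside $Q$ be exactly the above sequence, and leave all other randomness unchanged. This multiplies the probability by at least $(\lambda_1\delta)^j/j!\geq(\lambda_1\delta/J)^J$, and it results in the configuration $\zeta^*$. Hence
\[ \P\big(\xi'_s=\zeta\,,\,\text{(G2)}\big)\leq\Big(\frac J{\lambda_1\delta}\Big)^J\mu_s^\pi(\zeta^*)\,.\]
Each $\zeta^*$ arises from at most $2^K$ configurations $\zeta$, and the claim follows.
\end{proof}

We now combine the claims. By Claim~\ref{c:replace}, the left side in Lemma~\ref{l:density} is at most
\[ \sum_{u\in U_k}\ \sum_{S_1\subset S}\ \sum_{z\in S}\E\Big[|\cP_y|\,\one_{\{A_u^y\subset B(y,R)\}}\,\one_{\text{(G2),\,(G3)}}\sum_{\Gamma}f\Big(\Phi\big((\xi'_s\setminus S)\cup S_1,\omega_+^\Gamma\big)\Big)\Big]\,,\]
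where $S$ ranges over the subsets of $B(y,R)$ of size at most $K$, and $\Gamma$ over the paths from $(z,s)$.

Fix one term and condition on $\omega_+$. By Lemma~\ref{l:resample}, $|\cP_y|$ is then independent of the other factors. On $\{A_u^y\subset B(y,R)\}$ its conditional mean is at most $Ce^{-\gamma(t-u)}$, by~\eqref{eq-piv-phi}, \eqref{eq-below} and localization. The same lemma shows that $\xi'_s$ and the events (G2), (G3) are jointly independent of $\omega_+$. Claim~\ref{c:prune}, followed by Claim~\ref{c:surgery} with $g=P_uf$, therefore bounds the term by
\[ Ce^{-\gamma t}\,e^{(\gamma+2d\lambda)k}\,2^K\Big(\frac J{\lambda_1\delta}\Big)^J\mu_t^\pi(f)\,.\]
There are at most $k^{d+4}(CR^d)^K$ terms. By~\eqref{eq-scales}, this number times $2^K(J/(\lambda_1\delta))^J$ is $\exp(O(k^{11/12}\log(2k)))$ for fixed $W$, and so it is at most $C_We^k$. As $\gamma+2d\lambda+1\leq2\kappa$, the lemma follows.\qed

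\subsection{Existence of thin times: Proof of Lemma~\ref{l:tail}}
Since $k\leq t\leq\sqrt n$, an additive error $O(e^{-n})$ is negligible. By localization, applied to both $\omega$ and $\omega'$, we may thus work on $\Z^d$. By~\eqref{eq-piv-phi} and~\eqref{eq-below}, $\E|\cP_y|\leq Ce^{-\gamma t}$. So once $W$ is chosen, it suffices to treat large $k$. Consider the following events.
\begin{itemize}
\item[$E_1$:] $Z\not\subset B(y,R/2)$.
\item[$E_2$:] Some chain of at least $R/2$ arrows of $\omega$ in $[t-k,t]$ ends in $B(y,R/2)$.
\item[$E_3$:] One of $\omega,\omega'$ has more than $\frac12k^{d+2}$ marks in $[t-k,t]$ that involve a site of $Q$.
\item[$E_4$:] Condition (G3) fails for some $u\in U_k$.
\item[$E_5$:] $Z\subset B(y,R/2)$, and $\{u\in[0,k]:|A_u^Z|\leq K\}$ has Lebesgue measure less than $1$.
\end{itemize}

If none of them occurs then $G_k$ holds. Indeed, $A_u^Z\subset B(y,R)$ for all $u\leq k$, so $A_u^Z$ changes only at marks that involve $Q$. The depth intervals $[u,u+\delta]$, $u\in U_k$, that contain such a mark of $\omega$ or $\omega'$ have total length at most $k^{d+2}\delta<1$. Hence one of the other intervals contains a depth at which $|A^Z|\leq K$. Since $A^Z$ is constant on that interval, its left endpoint satisfies (G1)--(G3).

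It remains to show that $\E[|\cP_y|;E_i]\leq Ce^{-3\kappa k}e^{-\gamma t}$ for each $i$.

\subsubsection*{The event $E_1$}
We claim that for $z$ at distance $l\geq1$ from $y$,
\begin{equation}\label{eq-satellite}
\E\big[|\cP_y|\,;\,z\in Z\big]\leq Ce^{-cl}e^{-\gamma t}\,.
\end{equation}
Let $j=l/(6v)$. Suppose first that $j>t-1$, so that $t\leq2j=l/(3v)$. For the histories of $y$ and $z$ to meet, a chain of at least $l/2$ arrows must end at $y$ or at $z$. By~\eqref{eq-speed} this has probability at most $2e^{-l/2}$, and also $\E|A_t^y|^2\leq Ct^{2d}$. By Cauchy--Schwarz, the left side of~\eqref{eq-satellite} is at most $Ct^de^{-l/4}$. This suffices since $\gamma t\leq l/24$.

Now suppose that $j\leq t-1$. Let $T_y$ be the event that no chain of at least $l/3$ arrows in $[t-j,t]$ ends at $y$, and define $T_z$ likewise. By~\eqref{eq-speed} and~\eqref{eq-below}, the complement of $T_y\cap T_z$ contributes at most $Ce^{-l/3}e^{-\gamma(t-j)}$, and $\gamma j\leq l/48$.

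On $T_y\cap T_z$ the two histories do not meet by depth $j$, so $z\in Z$ forces both $A_j^y$ and $A_j^z$ to be nonempty. The variables $\Psi_c(A_j^y)\one_{T_y}$ and $\Psi_c(A_j^z)\one_{T_z}$ depend on disjoint sets of marks, and are thus independent. By~\eqref{eq-piv-phi} with $Z'=\{y,z\}$, followed by~\eqref{eq-below} and~\eqref{eq-small}, this case contributes at most
\[ Ce^{-\gamma(t-j)}\big(\E\,\Psi_c(\xi_j^0)\big)^2\leq Ce^{-\gamma t}e^{-\gamma j}\,.\]
This proves~\eqref{eq-satellite}. Summing over $z\notin B(y,R/2)$ gives $\E[|\cP_y|;E_1]\leq Ce^{-cWk}e^{-\gamma t}$, with $c$ independent of $W$. This is the required bound if $W$ is large.

\subsubsection*{The events $E_2$, $E_3$ and $E_4$}
Let $E$ be an event determined either by $\omega|_{(t-k,t]}$ or by $(\eta',\omega')$. By~\eqref{eq-below} in the first case, and by Lemma~\ref{l:resample} with $u=0$ in the second,
\[ \E\big[|\cP_y|\,;\,E\big]\leq Ce^{\kappa k}e^{-\gamma t}\,\P(E)\,.\]
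Each of $E_2,E_3,E_4$ is a union of at most two such events, so it suffices to bound their probabilities by $Ce^{-4\kappa k}$.

If $W\geq2v$ then $\P(E_2)\leq CR^de^{-R/2}$ by~\eqref{eq-speed}, which is small enough. We now fix $W\geq2v$ large enough for $E_1$. The two counts in $E_3$ are Poisson with mean $O(k^{d+1})$, so $\P(E_3)\leq Ce^{-k^2}$. Finally, a ball of radius $\ell$ has at least $\ell^2\geq k^{4/3}$ sites, since $d\geq2$. By~\eqref{eq-hole} and a union bound, $\P(E_4)\leq Ck^{2d+4}\exp(-ck^{4/3})$.

\subsubsection*{The event $E_5$}
There are too many possible sets $Z$ for a union bound, so we pass to a small subset. Assume $E_5$ and $\cP_y\neq\emptyset$. We claim that there is a set $Z'$ with $y\in Z'\subset Z$ and $|Z'|\leq K+1$ such that
\begin{equation}\label{eq-witness}
\{u\in[0,k]:|A_u^{Z'}|>K\}\quad\text{has measure at least }k/2-1\,.
\end{equation}
Start from $Z_1=\{y\}$. As long as $i\leq K$ and $A_{k/2}^{Z_i}\neq A_{k/2}^Z$, form $Z_{i+1}$ by adding to $Z_i$ a site of $Z$ that enlarges $A_{k/2}^{Z_i}$. Let $Z'$ be the final set. Two histories that are equal at some depth remain equal at all larger depths.

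If $A_{k/2}^{Z'}=A_{k/2}^Z$, then $A_u^{Z'}=A_u^Z$ on $[k/2,k]$, and~\eqref{eq-witness} follows from $E_5$. Otherwise $Z'=Z_{K+1}$. In that case, for every $u\leq k/2$, the sets $A_u^{Z_1}\subset\cdots\subset A_u^{Z_{K+1}}$ are distinct, and the first is nonempty. So $|A_u^{Z'}|>K$ on $[0,k/2]$, and again~\eqref{eq-witness} holds.

There are at most $(CR^d)^{K+1}$ choices for $Z'\subset B(y,R/2)$. By~\eqref{eq-piv-phi}, \eqref{eq-phi-psi} and~\eqref{eq-small-fat} at time $t-1$, for large $k$,
\[ \E\big[|\cP_y|\,;\,E_5\big]\leq(CR^d)^{K+1}\exp\big(\kappa k-c\sqrt K\,(k/2-1)\big)\,e^{-\gamma t}\leq C\exp(-ck^{9/8})\,e^{-\gamma t}\,.\]
This completes the proof.\qed

\section{Independent initial states}\label{sec:iid}

It remains to prove Part~2 of Theorem~\ref{thm-initial}. By \S\ref{sec:lower}, it suffices to verify~\eqref{eq-amplitude} for all $\rho$ but one. The issue is that the two terms of $m_\rho$ in~\eqref{eq-excess} have the same order and may cancel.

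\begin{lemma}
For every $\rho\in(0,1]$, the limit $a(\rho)=\lim e^{\gamma j}m_\rho(j)$ along integers $j\to\infty$ exists. It is strictly increasing in $\rho$.
\end{lemma}

\begin{proof}
On $\Z^d$, the integer times at which $|\xi_j^0|=1$ form a renewal process, by the Markov property and translation invariance. Let $(f_i)_{i\geq1}$ be its (defective) increment law. Then $u_j=e^{\gamma j}p(j)$ solves the renewal equation with weights $\tilde f_i=e^{\gamma i}f_i$. By Lemma~\ref{l:rate}, $c\leq u_j\leq C$. Hence $\sum_ju_jz^j=(1-\sum_i\tilde f_iz^i)^{-1}$ is finite for $0\leq z<1$ and diverges as $z\uparrow1$, which forces $\sum_i\tilde f_i=1$. As $\tilde f_1>0$, the discrete renewal theorem~\cite[Chapter~XIII]{Feller} shows that $u_j$ converges to a limit $u_\infty\geq c$.

Let $\psi$ be a translation-invariant function with $0\leq\psi\leq\Psi_b$ for some $b>0$, and put
\[ w_\psi(i)=e^{\gamma i}\,\E\big[\psi(\xi_i^0)\,;\,|\xi_l^0|\neq1\text{ for }l=1,\ldots,i\big]\,.\]
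Decomposing at the last renewal gives
\[ e^{\gamma j}\,\E\,\psi(\xi_j^0)=\sum_{i=0}^ju_{j-i}\,w_\psi(i)\,.\]
The left side is bounded, by~\eqref{eq-small}, and $u_{j-i}\geq c$. So $w_\psi$ is summable, and the left side converges to $u_\infty\sum_iw_\psi(i)$.

The choice $\psi(A)=h(A)\one_{\{A\neq\emptyset\}}$ shows that $e^{\gamma j}m(j)$ converges. The choice $\psi(A)=(1-\rho)^{|A|}\one_{\{A\neq\emptyset\}}$ shows that $e^{\gamma j}D_\rho(j)$ converges. In the second case every $w_\psi(i)$ is nonincreasing in $\rho$, and $w_\psi(0)=1-\rho$ is strictly decreasing. Thus $a(\rho)$ exists and is strictly increasing.
\end{proof}

A strictly increasing function has at most one zero, and~\eqref{eq-amplitude} holds whenever $a(\rho)\neq0$. This completes the proof of Theorem~\ref{thm-initial}.\qed

\begin{remark*}
At a density with $a(\rho)=0$, Part~1 of Theorem~\ref{thm-initial} still gives mixing by time $t_n+O(1)$. We do not determine whether mixing from this density is faster.
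\end{remark*}

\end{document}
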